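\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}

\title{Typical periodic optimization of smooth potentials\\ for quasiconformal hyperbolic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conjectures of Hunt--Ott and Yuan--Hunt predict that the largest average of a typical smooth function over a hyperbolic system is attained on a periodic orbit. For flows, generic periodicity is known for H\"older and $C^1$ functions. We prove it in every $C^r$ topology, $2\le r\le\infty$, for basic sets whose stable and unstable derivatives are quasiconformal. For finite $r$ the property is also prevalent. This settles the smooth problem for all three-dimensional Axiom~A flows and for geodesic flows of closed hyperbolic manifolds of any dimension.

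\medskip\noindent\textbf{Keywords:} ergodic optimization, typical periodic optimization, hyperbolic flows, sub-actions, word complexity.

\medskip\noindent\textbf{Mathematical subject classification:} 37D20, 37D40, 37C20, 37B10.
\end{abstract}

\section{Introduction}

Let $(\phi_t)$ be a $C^\infty$ flow on a closed manifold $M$, and let $\Lambda\subset M$ be a compact invariant set. To a continuous \emph{potential} $f:M\to\R$ one associates the number
$$\beta(f):=\max_\mu\int f\,d\mu,$$
where $\mu$ ranges over the invariant probability measures on $\Lambda$. A measure that attains this value is called \emph{maximizing}. We refer to \cite{Boc18,Jen19} for surveys.

On numerical evidence, Hunt and Ott \cite{HO96} conjectured that, over a chaotic system, almost every smooth potential is maximized by a periodic orbit (see \cite{YHO00} for continuous time). Yuan and Hunt \cite{YH99} formulated the topological version, which asks for an open and dense set of such potentials when the dynamics is uniformly hyperbolic.

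The problem is well understood in low regularity. Contreras \cite{Con16} solved the topological version for expanding maps and Lipschitz potentials. Huang, Lian, Ma, Xu and Zhang treated H\"older and $C^1$ potentials over Axiom~A attractors, for maps \cite{HLMXZa} and for flows \cite{HLMXZb}. After the work of Bochi and Zhang \cite{BZ16}, prevalence was obtained by Hao, Koval and Li \cite{HKL26} for Lipschitz potentials on subshifts of finite type. For the related problem of Ma\~n\'e in the $C^2$ topology, see \cite{Con24}.

The topological results penalize the distance to a long periodic orbit. Such a perturbation cannot be kept small in $C^r$ for large $r$, and for flows \cite{HLMXZb} contains only partial results beyond $C^1$. The closest work in high regularity is that of Gao, Shen and Zhang \cite{GSZ25}, who settle the problem for analytic expanding maps of the circle. Their last step relies on the phase space being one-dimensional. We know of no Anosov flow for which the conclusion had been established in the $C^\infty$ topology.

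Here we prove both conjectures for a class of flows which exists in all dimensions and which includes every hyperbolic flow in dimension three.

\subsection{Statement of the result}

By a \emph{basic set} we mean a compact, transitive, locally maximal hyperbolic set $\Lambda$ without equilibria, in which closed orbits are dense. Let $E^s$ and $E^u$ be its strong stable and unstable bundles. We say that $\Lambda$ is \emph{quasiconformal} if there is a constant $C$ such that
\begin{equation}\label{qc}
\|D\phi_t\,v\|\le C\,\|D\phi_t\,v'\|\qquad\text{for all }t\in\R,
\end{equation}
whenever $x\in\Lambda$ and $v,v'$ are unit vectors, both in $E^s(x)$ or both in $E^u(x)$. No relation between the rates of contraction and expansion is required.

A potential $f\in C^1(M)$ is \emph{locked} if there is a closed orbit $O\subset\Lambda$ whose invariant probability $\mu_O$ is the unique maximizing measure of every potential in a $C^1$-neighborhood of $f$.

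Following \cite{HSY92}, a Borel subset of a separable Banach space is \emph{shy} if some compactly supported probability measure vanishes on all of its translates. Its complement is then \emph{prevalent}. Countable unions of shy sets are shy, and prevalent sets are dense.

\begin{theorem}\label{main}
Let $\Lambda$ be a quasiconformal basic set of a $C^\infty$ flow. For every integer $r\ge2$, the locked potentials form an open, dense and prevalent subset of $C^r(M)$. They also form an open and dense subset of $C^\infty(M)$.
\end{theorem}

The proof does not construct the closed orbit. It shows that a typical non-periodic maximizing set would have two incompatible properties. On the one hand, its word frequencies are so rigid that it has cyclic factors of arbitrarily large order. On the other hand, the existence of a sub-action forces certain Birkhoff sums along four orbits to be almost zero, and typically they are not. This prevents the branching that the cyclic factors require.

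Several ingredients come from elsewhere. The four-orbit inequality is the exchange argument of Aubry--Mather theory. The plan of deriving identities from non-periodicity and destroying them by transversality is that of \cite{GSZ25}, which builds on Bousch \cite{Bou00} and Tsujii \cite{Tsu01}. Lemma~\ref{rigid} adapts ideas used by Morris \cite{Mor08,Mor21} for zero entropy and for prevalent uniqueness. Lemma~\ref{count} adapts Gusfield's bound for parametric shortest paths \cite{Gus80} (see also \cite{GR18}). Hypothesis~\eqref{qc} is needed in Section~\ref{four}, and we do not settle the conjectures for flows that violate it.

The next subsection gives applications. Section~\ref{prelim} contains the reduction to symbolic dynamics and the geometric estimates, and Section~\ref{proof} contains the proof of the theorem. Two auxiliary facts about maximizing measures are proved in the Appendix.

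\subsection{Examples}

If $\dim M=3$, a basic set is either a single closed orbit, for which there is nothing to prove, or has one-dimensional bundles $E^s$ and $E^u$, for which \eqref{qc} is automatic. The invariant measures of an Axiom~A flow are carried by finitely many basic sets and equilibria. The maxima of $f$ over these disjoint pieces are pairwise distinct for an open and prevalent set of potentials, as one sees by adding multiples of bump functions. We thus obtain the following.

\begin{corollary}
Consider a $C^\infty$ Axiom~A flow on a closed three-manifold $M$, and let $2\le r\le\infty$. Every potential in an open and dense subset of $C^r(M)$ has a unique maximizing measure, carried by a closed orbit or by an equilibrium. For finite $r$, this subset can be taken prevalent.
\end{corollary}

The geodesic flow of a closed connected manifold of negative curvature is a transitive Anosov flow. In curvature $-1$, its derivative multiplies the length of each stable vector by $e^{-t}$ and that of each unstable vector by $e^t$.

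\begin{corollary}
Let $N$ be a closed connected surface of negative curvature, or a closed connected manifold of curvature $-1$ and arbitrary dimension. For an open and dense set of $C^\infty$ functions on the unit tangent bundle of $N$, the unique maximizing measure is carried by a closed geodesic. The same holds for every smooth time change of the geodesic flow.
\end{corollary}

For the last assertion, note that \eqref{qc} can be read in the quotient of $TM$ by the flow direction, so it is preserved by time changes.

\section{Preliminaries}\label{prelim}

From now on $\Lambda$ is a quasiconformal basic set which is not a single closed orbit.

\subsection{Some facts about subshifts and horseshoes}

Let $K\subset\cA^\Z$ be a subshift over a finite alphabet, with shift map $\sigma$. We write $\cL_n$ for the set of its words of length $n$, and $p(n):=\#\cL_n$. If $K$ is infinite, then $p$ is strictly increasing and $p(n)>n$ (Morse--Hedlund). A word is \emph{left special} or \emph{right special} if it has at least two one-letter extensions on that side.

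Let $K^{(n)}$ be the set of sequences all of whose $n$-words belong to $\cL_n$. These are the bi-infinite walks in the \emph{Rauzy graph} $\Gamma_n$, where each word of $\cL_n$ is an edge from its prefix to its suffix of length $n-1$. An invariant probability on $K^{(n)}$ defines a circulation on $\Gamma_n$. Its values on $n$-words are therefore a convex combination of those of the periodic measures given by simple cycles.

We use two known results. The first is the existence of sub-actions, or Ma\~n\'e's lemma \cite{CLT01,Bou11}. The second is due to Bressaud and Quas \cite{BQ07}.

\begin{lemma}\label{mane}
Let $\Phi$ be a H\"older function on an irreducible subshift of finite type, whose largest integral over invariant probabilities is $0$. There is a H\"older function $h$ such that
$$R:=h\circ\sigma-h-\Phi\ge0 .$$
The H\"older exponent and norm of $h$ are controlled by those of $\Phi$. In particular, an invariant probability is maximizing if and only if $R$ vanishes on its support.
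\end{lemma}

\begin{lemma}\label{bq}
For every nonempty subshift $K$, the set $K^{(n)}$ contains a periodic orbit of period $e^{o(n)}$ as $n\to\infty$.
\end{lemma}

We call \emph{horseshoe} a compact, invariant, locally maximal set $\Lambda'\subset\Lambda$ for which there is an open subset $D$ of a small transverse disc with the following properties. The set $X:=\Lambda'\cap D$ is compact and meets every orbit of $\Lambda'$. The first return time $\tau$ and the first return map $P$ to $D$ are smooth near $X$. Finally, $P|_X$ is conjugate to an irreducible subshift of finite type.

\begin{lemma}\label{horse}
There are at most countably many horseshoes, and every minimal set of $\Lambda$ is contained in one of them.
\end{lemma}

\begin{proof}
A locally maximal set is determined by an isolating neighborhood, which may be chosen as a finite union of sets from a countable basis. This gives the first claim.

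Let $Z\subset\Lambda$ be minimal. By a theorem of Bowen \cite{Bow73}, $Z$ is one-dimensional, so it meets a small transverse disc in a totally disconnected set. Choose a relatively compact open subset $D$ of such a disc with $Y:=Z\cap D\neq\emptyset$ and $Z\cap\partial D=\emptyset$. Then $Y$ is compact and, by minimality, all its points return to $D$. Since $Z$ avoids $\partial D$, the return time and the return map are smooth near $Y$.

Thus $Y$ is a totally disconnected hyperbolic set of $P$, and Anosov's construction \cite{Ano10} applies. Code $Y$ by a clopen partition of small diameter, obtaining a minimal subshift $K$. For large $n$, the sequences of $K^{(n)}$ define fine pseudo-orbits. The orbits that shadow them form a hyperbolic set $X\supset Y$ close to $Y$. Itineraries conjugate $X$ to the irreducible subshift $K^{(n)}$. Every orbit that stays near $X$ has its itinerary in $K^{(n)}$, so $X$ is locally maximal by expansiveness. The flow saturation of $X$ lies in $\Lambda$, because $\Lambda$ is locally maximal.
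\end{proof}

\subsection{Birkhoff sums along four orbits}\label{four}

Fix a horseshoe. We regard $D$ as a subset of the unit ball of $\R^d$, and we identify $(X,P)$ with a one-step subshift of finite type over an alphabet $\cA$ whose one-letter cylinders are small. Maps defined near $X$, including $P$ and $\tau$, are extended to $\R^d$ by a cutoff. The letter $C$ denotes positive constants that may change from line to line, and $\asymp$ denotes equality up to such a factor.

The stable and unstable bundles of $P$, still written $E^s$ and $E^u$, are obtained by projecting those of the flow along the flow direction. They therefore satisfy the analogue of \eqref{qc}. Fix $\theta\in(0,1)$ such that $\|DP^j|_{E^s}\|$ and $\|DP^{-j}|_{E^u}\|$ are at most $C\theta^j$ for $j\ge0$, and such that
\begin{equation}\label{metric}
|x-y|\le C\theta^m\ \text{ if }x_{[-m,m]}=y_{[-m,m]},\qquad
|x-y|\ge e^{-C(m+1)}\ \text{ otherwise.}
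\end{equation}
By quasiconformality,
\begin{equation}\label{det}
\log\|DP^j|_{E^s(x)}\|=\sum_{i=0}^{j-1}\psi^s(P^ix)+O(1),\qquad
\psi^s:=\frac{\log|\det DP|_{E^s}|}{\dim E^s},
\end{equation}
and $\psi^s$ is H\"older. This statement and the next have obvious unstable counterparts.

\begin{lemma}\label{dist}
If $x,y\in X$ agree on $[0,\infty)$, then
$|P^jx-P^jy|\asymp\|DP^j|_{E^s(x)}\|\,|x-y|$ for all $j\ge0$.
\end{lemma}

\begin{proof}
Let $v_j$ be the $E^s(P^jx)$-component of $P^jy-P^jx$. The two points lie on a local stable manifold, so $|v_j|\asymp|P^jy-P^jx|\le C\theta^j$ and $v_{j+1}=DP\,v_j+O(|v_j|^2)$. Put $\eta_j:=(DP^j|_{E^s(x)})^{-1}v_j$. Quasiconformality gives
$$|v_j|\asymp\|DP^j|_{E^s(x)}\|\,|\eta_j|\qquad\text{and}\qquad|\eta_{j+1}-\eta_j|\le C\theta^j|\eta_j| .$$
The boundedly many initial steps with $C\theta^j>1/2$ are controlled because $P|_X$ is bi-Lipschitz. Hence $|\eta_j|\asymp|\eta_0|$.
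\end{proof}

Let $w$ be an admissible word of length $n\ge1$, placed at the positions $1,\dots,n$. Choose a point $x_w\in X$ with $w$ at these positions, and set, for $0\le j\le n$,
$$s_j:=\|DP^j|_{E^s(x_w)}\|,\qquad u_j:=\|DP^{j-n}|_{E^u(P^nx_w)}\|,\qquad
\kappa(w):=\max_{0\le j\le n}s_ju_j .$$
By \eqref{det}, another choice of $x_w$ changes these numbers by bounded factors. We also put $s_j:=\theta^{j-n}s_n$ for $j>n$ and $u_j:=\theta^{-j}u_0$ for $j<0$.

Take left-infinite extensions $\alpha_0,\alpha_1$ and right-infinite extensions $\zeta_0,\zeta_1$ of $w$. They define four points $x^{il}:=\alpha_iw\zeta_l$ of $X$. If the last $k\ge0$ letters of $\alpha_0$ and $\alpha_1$ coincide, then \eqref{metric} and Lemma~\ref{dist} give
\begin{equation}\label{sides}
|P^jx^{1l}-P^jx^{0l}|\le
\begin{cases}C\theta^ks_j,&j\ge0,\\ C\min\{1,\theta^{k+j}\},&j<0.\end{cases}
\end{equation}
If their last letters differ, this distance is $\asymp s_j$ for $0\le j\le n$. Symmetric estimates hold for $|P^jx^{i1}-P^jx^{i0}|$, with $u_j$ in place of $s_j$.

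For a H\"older function $\Psi$ on $X$, define
$$[\Psi]_j:=\Psi(P^jx^{00})-\Psi(P^jx^{10})-\Psi(P^jx^{01})+\Psi(P^jx^{11}),$$
$$\Delta_\Psi=\Delta_\Psi(\alpha_0,\alpha_1;\zeta_0,\zeta_1):=\sum_{j\in\Z}[\Psi]_j .$$
The series converges absolutely, and it vanishes if $\Psi=h\circ P-h$ with $h$ H\"older. It is antisymmetric and additive in each pair of arguments; for instance,
$\Delta_\Psi(\alpha_0,\alpha_2;\cdot)=\Delta_\Psi(\alpha_0,\alpha_1;\cdot)+\Delta_\Psi(\alpha_1,\alpha_2;\cdot)$.
We write $\xi_j:=[\mathrm{id}]_j\in\R^d$.

\begin{lemma}\label{upper}
Suppose that $\alpha_0,\alpha_1$ have the same last $k\ge0$ letters, or that $\zeta_0,\zeta_1$ have the same first $k$ letters. Then
$$\sum_{j\in\Z}|\xi_j|\le C(n+k)\theta^k\kappa(w)\qquad\text{and}\qquad
|\Delta_\Psi|\le C\|\Psi\|_{C^2}(n+k)\theta^k\kappa(w).$$
\end{lemma}

\begin{proof}
By symmetry we treat the first case. Let
$$e_j:=\max_l|P^jx^{1l}-P^jx^{0l}|\cdot\max_i|P^jx^{i1}-P^jx^{i0}| .$$
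By \eqref{sides}, we have $e_j\le C\theta^k\kappa(w)$ for $-k\le j\le n$, and this bound decays geometrically outside that range. Hence $\sum_je_j\le C(n+k)\theta^k\kappa(w)$.

With $\delta^l:=P^jx^{1l}-P^jx^{0l}$, we have $\xi_j=\delta^1-\delta^0$ and
$$[\Psi]_j=\int_0^1\Big(D\Psi(P^jx^{01}+s\delta^1)\,\delta^1-D\Psi(P^jx^{00}+s\delta^0)\,\delta^0\Big)\,ds .$$
Both $|\xi_j|$ and the distance between the two base points are at most $2\max_i|P^jx^{i1}-P^jx^{i0}|$. Therefore
\begin{equation}\label{taylor}
[\Psi]_j=D\Psi(P^jx^{00})\,\xi_j+O(\|\Psi\|_{C^2}\,e_j).
\end{equation}
Taking $\Psi=P$, we get $\xi_{j+1}=DP(P^jx^{00})\,\xi_j+O(e_j)$. The sequence $(\xi_j)$ is bounded. Solving its stable component from the past and its unstable component from the future gives $|\xi_j|\le C\sum_i\theta^{|i-j|}e_i$. This proves the first inequality, and the second follows from \eqref{taylor}.
\end{proof}

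\section{Proof of Theorem~\ref{main}}\label{proof}

Fix a horseshoe and an integer $r\ge2$. For an admissible word $c$ of length $2m+1$, $m\ge1$, let $[c]:=\{x\in X:x_{[-m,m]}=c\}$. By \eqref{metric}, there is a smooth function $\chi_c$ that restricts on $X$ to the indicator of $[c]$ and satisfies $\|\chi_c\|_{C^r}\le e^{Cm}$. We take all the $\chi_c$ with support in a fixed compact subset of $D$.

Let $z_1,\dots,z_d$ be the coordinates of $\R^d$ and put $z_0:=1$. Choose $B$ so large that the functions
$$G_{c,i}:=e^{-Bm}\chi_c\,z_i\qquad(|c|=2m+1,\ 0\le i\le d)$$
have summable $C^r$ norms. Let $\Omega$ be the product of copies of $[0,1]$ indexed by the pairs $(c,i)$, with the product Lebesgue measure. A \emph{line} of $\Omega$ is obtained by freezing all coordinates but one. Given a $C^2$ function $F$ defined near $X$, set
$$F_\omega:=F+\sum_{c,i}\omega_{c,i}G_{c,i},\qquad
\beta(\omega):=\max_\nu\frac{\int F_\omega\,d\nu}{\int\tau\,d\nu},$$
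where $\nu$ ranges over the $P$-invariant probabilities on $X$.

\begin{proposition}\label{prop}
For every $F$ and almost every $\omega\in\Omega$, the value $\beta(\omega)$ is attained by a unique measure, and this measure is periodic.
\end{proposition}

Let us first deduce the theorem. Take a smooth function $\rho$ of integral one, supported in a short interval $(0,\epsilon)$. To $G=\sum\omega_{c,i}G_{c,i}$ we associate the function $g_\omega\in C^r(M)$ given by $g_\omega(\phi_tz):=\rho(t)G(z)$ for $z\in D$ and $0<t<\epsilon$, and equal to zero elsewhere. If $f\in C^r(M)$ and $F(z):=\int_0^{\tau(z)}f(\phi_tz)\,dt$, the averages of $f+g_\omega$ over invariant measures of the horseshoe are the ratios above. The law of $g_\omega$ is compactly supported. Proposition~\ref{prop} therefore shows that the Borel set of those $f$ whose maximizing measure \emph{on this horseshoe} is not unique and periodic is shy.

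By Lemma~\ref{app}(i) in the Appendix and Lemma~\ref{horse}, every $f$ has a maximizing measure carried by one of countably many horseshoes. Hence, outside a shy set, $f$ has a maximizing measure of the form $\mu_O$.

For each of the countably many closed orbits $O$, take a smooth $\psi\ge0$ that vanishes exactly on $O$. By Lemma~\ref{app}(ii), the closed set of potentials that are maximized by $\mu_O$ but are not locked meets each line parallel to $\psi$ at most once. So it is shy as well. Thus the locked potentials are prevalent in $C^r(M)$, and in particular dense. They form an open set by definition. Since this holds for every $r$ and smooth functions are dense in $C^r(M)$, the statement for $C^\infty(M)$ follows.

It remains to prove Proposition~\ref{prop}. Constants may now depend on $r$ and $F$, but they depend on $\omega$ only where this is indicated.

\subsection{Rigidity of frequencies}

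The \emph{deficit} of an invariant probability $\nu$ is the number $\beta(\omega)-\int F_\omega\,d\nu/\int\tau\,d\nu$. Let $R_\omega\ge0$ be given by Lemma~\ref{mane} for $\Phi_\omega:=F_\omega-\beta(\omega)\tau$. The $C^2$ norm of $\Phi_\omega$ and the H\"older norm of $R_\omega$ are bounded uniformly in $\omega$.

\begin{lemma}\label{rigid}
There are a constant $A$ and an integer $\lambda\ge2$ with the following property. For almost every $\omega$, there is a unique maximizing measure $\mu=\mu_\omega$, and its support $K=K_\omega$ is minimal and has zero topological entropy. Moreover, for all $n$ beyond a measurable threshold $n_0(\omega)$:
\begin{enumerate}
\item[(i)] if $\nu$ has deficit at most $e^{-An}$, then $\sum_{|w|=n}|\nu[w]-\mu[w]|\le e^{-n}$;
\item[(ii)] every invariant probability on $K^{(\lambda n)}$ agrees with $\mu$ on words of length $n$, and $\mu[w]>2e^{-n}$ for all $w\in\cL_n$.
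\end{enumerate}
\end{lemma}

\begin{proof}
Let $|c|=2n+1$ and $\eta:=e^{-An/2}$. Regard $\beta$ as a function of the single variable $s=\omega_{c,0}\in\R$. It is convex, with right derivative $\beta'$ in $[0,1/\min\tau]$. Each $\nu$ defines an affine minorant of $\beta$ with slope $e^{-Bn}\nu[c]/\int\tau\,d\nu$. If $\nu$ has deficit at most $\eta^2$ at $s$, this slope lies between $\beta'(s-\eta)-\eta$ and $\beta'(s+\eta)+\eta$. Since
$$\int_0^1\big(\beta'(s+\eta)-\beta'(s-\eta)\big)\,ds\le C\eta,$$
any two such slopes differ by at most $3\sqrt\eta$, except with probability $C\sqrt\eta$.

There are at most $(\#\cA)^{2n+1}$ words $c$. For large $A$, the Borel--Cantelli lemma shows that almost surely no exception occurs for large $n$. Any two measures $\nu,\nu'$ of deficit at most $e^{-An}$ then satisfy
$$\sum_c\Big|\frac{\nu[c]}{\int\tau\,d\nu}-\frac{\nu'[c]}{\int\tau\,d\nu'}\Big|\le3(\#\cA)^{2n+1}e^{(B-A/4)n}.$$
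Normalizing these two vectors, we obtain $\sum_c|\nu[c]-\nu'[c]|\le e^{-n}$ if $A$ is large. This proves uniqueness and (i). By Lemma~\ref{mane}, all invariant probabilities on $K$ are maximizing. So $K$ is uniquely ergodic, and it is minimal because it is the support of $\mu$.

The function $R_\omega$ is H\"older and vanishes on $K$. We can thus fix $\lambda$ so that every invariant probability on $K^{(\lambda n)}$ has deficit at most $e^{-An}$. Apply (i) to the periodic orbit provided by Lemma~\ref{bq}. We find $e^{o(n)}$ words of length $n$ with total $\mu$-measure at least $1-e^{-n}$. Hence $\mu$ has zero entropy, and so does $K$ by the variational principle.

In particular $p(\lambda n)\le e^{n/3}$ for large $n$. The frequency of an $n$-word along a simple cycle of $\Gamma_{\lambda n}$ is then a fraction with denominator at most $e^{n/3}$. Two distinct such fractions differ by at least $e^{-2n/3}>2e^{-n}$. By (i), all simple cycles have the same frequencies. These are then the frequencies of every invariant probability on $K^{(\lambda n)}$, including $\mu$, and the nonzero ones are at least $e^{-n/3}$.
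\end{proof}

Let $\Omega_\infty$ be the set of parameters for which Lemma~\ref{rigid} applies and $K_\omega$ is infinite. We must show that it has measure zero. The map $\omega\mapsto\mu_\omega$ is continuous on the set where the maximizing measure is unique, so all the sets considered below are measurable.

\begin{lemma}\label{conseq}
Let $\omega\in\Omega_\infty$ and $n\ge n_0(\omega)$.
\begin{enumerate}
\item[(i)] There are an integer $q_n\ge p(n)$ and a map $\gamma_n:K\to\Z/q_n\Z$, depending only on $x_{[1,\lambda n]}$, such that $\gamma_n\circ\sigma=\gamma_n+1$.
\item[(ii)] No word of $K$ of length $(\lambda+1)n$ has a period $\le n$.
\item[(iii)] Every H\"older function $\psi$ with $\int\psi\,d\mu=0$ has bounded Birkhoff sums on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $q_n$ be the least common denominator of the numbers $\mu[w]$, $w\in\cL_n$. They are positive and add up to one, so $q_n\ge p(n)$. By Lemma~\ref{rigid}(ii), $q_n$ divides the length of every closed walk in the strongly connected graph $\Gamma_{\lambda n}$. Label each vertex by the length modulo $q_n$ of any walk that reaches it from a base vertex. This defines $\gamma_n$.

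(ii) Such a word would give a periodic orbit of period $\le n$ in $K^{(\lambda n)}$. By Lemma~\ref{rigid}(ii) we would get $p(n)\le n$.

(iii) Suppose first that $\psi$ depends on $n$ consecutive coordinates. An orbit segment is a walk in $\Gamma_{\lambda n}$. Erase simple cycles one at a time; each contributes zero to the sum, and at most $p(\lambda n)$ edges remain. The Birkhoff sums are thus bounded by $p(\lambda n)\|\psi\|_\infty$. A H\"older function of mean zero is a series of such functions with norms exponentially small in $n$, while $p(\lambda n)=e^{o(n)}$.
\end{proof}

\subsection{Rectangles are unlikely}

A \emph{$k$-rectangle} $\cR$ over a word $w$ consists of four admissible words $a_iwb_l$, $i,l\in\{0,1\}$, where $a_0,a_1,b_0,b_1$ have length $k$, the last letters of $a_0,a_1$ differ, and the first letters of $b_0,b_1$ differ. We say that $K$ \emph{contains} $\cR$ if all four words occur in $K$. In that case, $K$ contains a $k'$-rectangle over $w$ for every $1\le k'\le k$.

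For each $\cR$ we fix, independently of $\omega$, infinite extensions $\alpha_i$ of $a_i$ and $\zeta_l$ of $b_l$, and we write $\Delta^\cR_\Psi:=\Delta_\Psi(\alpha_0,\alpha_1;\zeta_0,\zeta_1)$.

\begin{lemma}\label{small}
If $K_\omega$ contains a $k$-rectangle $\cR$ over a word $w$ of length $n\ge k$, then
$$|\Delta^\cR_{F_\omega}-\beta(\omega)\Delta^\cR_\tau|\le Cn\theta^k\kappa(w).$$
\end{lemma}

\begin{proof}
Take points $\alpha_0'w\zeta_0'$ and $\alpha_1'w\zeta_1'$ of $K_\omega$ that extend $a_0wb_0$ and $a_1wb_1$. The function $R_\omega$ vanishes on their orbits and is nonnegative on the two mixed orbits. Hence
$$\Delta_{\Phi_\omega}(\alpha_0',\alpha_1';\zeta_0',\zeta_1')=-\Delta_{R_\omega}(\alpha_0',\alpha_1';\zeta_0',\zeta_1')\ge0 .$$
Replace the four primed arguments by the unprimed ones, one at a time. By additivity and Lemma~\ref{upper}, each replacement changes the value by at most $Cn\theta^k\kappa(w)$. Thus $\Delta^\cR_{\Phi_\omega}\ge-Cn\theta^k\kappa(w)$. The words $a_0wb_1$ and $a_1wb_0$ give the same bound for $-\Delta^\cR_{\Phi_\omega}$.
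\end{proof}

Put $m(n):=\lceil4\log n/|\log\theta|\rceil$. We call a word $w$ of large length $n$ \emph{regular} if
$$\kappa(w)\le n\max\{s_n,u_0\}$$
and neither its first nor its last $2m(n)$ letters form a word with a period $\le\sqrt{m(n)}$. This notion does not involve $\omega$.

For $\omega\in\Omega_\infty$, all sufficiently long words of $K_\omega$ are regular. Indeed, the condition on periods follows from Lemma~\ref{conseq}(ii). By \eqref{det} and Lemma~\ref{conseq}(iii), $\log(s_ju_j)$ differs from an affine function of $j\in[0,n]$ by at most a constant depending on $\omega$, which gives the bound on $\kappa(w)$.

\begin{lemma}\label{slab}
Let $n$ be large and $k\le n$. To every $k$-rectangle $\cR$ over a regular word $w$ of length $n$ one can assign an index $(c,i)$, with $|c|=2m(n)+1$, such that the following holds. On every line in the direction $(c,i)$, the parameters for which $K_\omega$ contains $\cR$ lie in an interval of length $n^C\theta^k$.
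\end{lemma}

\begin{proof}
Write $m=m(n)$ and $j_0:=n+1-m$. We assume that $s_{j_0}\ge u_m$; the other case is obtained by reversing time. Then
\begin{equation}\label{gain}
s_{j_0}\ge C^{-1}\theta^{-m}\max\{s_n,u_0\}\ge C^{-1}n^3\kappa(w).
\end{equation}
Let $c$ consist of the last $2m$ letters of $w$ followed by the first letter of $b_0$. Then $y:=P^{j_0}x^{00}$ belongs to $[c]$. The vector $\delta:=P^{j_0}x^{10}-y$ has length $\asymp s_{j_0}$ and is almost parallel to $E^s(y)$. Choose a linear form $\ell$ of norm one that vanishes on $E^u(y)$ and satisfies $|\ell(\delta)|\ge C^{-1}s_{j_0}$. We estimate the terms $[\chi_c\ell]_j$ in four ranges.

\emph{For $j=j_0$}, the iterates of $x^{00}$ and $x^{10}$ are in $[c]$ and the other two are not. The term equals $-\ell(\delta)$.

\emph{For $j>j_0$}, the iterates of $x^{0l}$ and $x^{1l}$ visit $[c]$ simultaneously. By \eqref{sides}, the term is $O(\theta^{j-j_0}s_{j_0})$. A visit with $j-j_0\le\sqrt m$ would make $j-j_0$ a period of the last $2m$ letters of $w$, which is excluded. The total is $O(\theta^{\sqrt m}s_{j_0})$.

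\emph{For $m<j<j_0$}, the window $[j-m,j+m]$ lies inside $w$, so the four points visit $[c]$ simultaneously. The term is $0$ or $\ell(\xi_j)$. By Lemma~\ref{upper} and \eqref{gain}, the total is $O(n\kappa(w))=O(n^{-2}s_{j_0})$.

\emph{For $j\le m$}, the iterates of $x^{i0}$ and $x^{i1}$ visit $[c]$ simultaneously. They lie on a common local unstable manifold, at distance at most $C\theta^{m-j}u_m\le C\theta^{m-j}s_{j_0}$. During a visit both are $C\theta^m$-close to $y$, so their difference makes with $E^u(y)$ an angle that tends to zero uniformly as $n\to\infty$. The total is $o(s_{j_0})$.

Hence $|\Delta^\cR_{\chi_c\ell}|\ge C^{-1}s_{j_0}$. By \eqref{gain}, some $i\in\{1,\dots,d\}$ satisfies $|\Delta^\cR_{\chi_cz_i}|\ge n^2\kappa(w)$.

On a line in the direction $(c,i)$, the function $\Delta^\cR_{F_\omega}$ is therefore affine, with slope of modulus at least $e^{-Bm}n^2\kappa(w)$. On the same line $\beta$ is $Ce^{-Bm}$-Lipschitz, and $|\Delta^\cR_\tau|\le Cn\kappa(w)$ by Lemma~\ref{upper}. So $\Delta^\cR_{F_\omega}-\beta(\omega)\Delta^\cR_\tau$ is monotone, and it varies at a rate at least $\frac12e^{-Bm}n^2\kappa(w)$. We conclude by Lemma~\ref{small}, since $e^{Bm}\le n^C$.
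\end{proof}

The next lemma turns a bound on the words seen along a line into a bound on the complexity of a single $K_\omega$. We write $L(n):=\log p(n)$.

\begin{lemma}\label{union}
There is a constant $C_1$ with the following property. Let $E\subset\Omega_\infty$ be measurable and let $H$ be a non-decreasing nonnegative function. Suppose that, for all large $n$,
$$k(n):=\lceil C_1(H(n)+\log n)\rceil\le n$$
and that, on every line $J$, at most $e^{H(n)}$ words of length $3n$ occur in $\bigcup_{\omega\in E\cap J}K_\omega$. Then, for almost every $\omega\in E$ and all large $n$:
\begin{enumerate}
\item[(i)] $K_\omega$ contains no $k(n)$-rectangle over a word of length $n$;
\item[(ii)] $K_\omega$ has at most $C_\omega\,p(k(n))^3$ left or right special words of length $n$;
\item[(iii)] $L(n)\le3L(k(n))+2\log n$.
\end{enumerate}
\end{lemma}

\begin{proof}
A rectangle is determined by the two words $a_0wb_0$ and $a_1wb_1$. On a given line, at most $e^{2H(n)}$ rectangles as in (i) can therefore occur for parameters in $E$. There are at most $n^C$ indices $(c,i)$ with $|c|=2m(n)+1$. By Lemma~\ref{slab} and Fubini's theorem, the set of $\omega\in E$ for which (i) fails over a regular word has measure at most $n^Ce^{2H(n)}\theta^{k(n)}$. This is at most $n^{-2}$ if $C_1$ is large. The Borel--Cantelli lemma gives (i) for all $n\ge n_1(\omega)$.

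Let $k=k(n)$. To a right special word $v$ of length $n$, attach its prefix of length $k$, its suffix of length $n_1(\omega)$, and a pair $b_0,b_1$ of right extensions of length $k$ with different first letters. Suppose that $v\neq v'$ have the same data, and let $w$ be their longest common suffix. Then $n_1(\omega)\le|w|\le n$, and $w$ is preceded by at least $k$ letters in both words. This yields a $k$-rectangle over $w$, which contradicts (i) because $k\ge k(|w|)$. Left special words are treated symmetrically, and (ii) follows.

Finally, $p(n+1)-p(n)$ is at most $\#\cA$ times the number of right special words of length $n$. So $p(n)\le C_\omega\,n\,p(k(n))^3$, which gives (iii).
\end{proof}

\subsection{Counting languages along a line}

\begin{lemma}\label{count}
Let $n_1\ge3$, and let $\bar L\ge1$ be non-decreasing on $[n_1,\infty)$. Let $E$ be the set of $\omega\in\Omega_\infty$ such that $n_0(\omega)\le n_1$ and $L(n)\le\bar L(n)$ for all $n\ge n_1$. Then, for all large $n$ and every line $J$, at most $\exp(C\bar L(n)^2\log n)$ words of length $n$ occur in $\bigcup_{\omega\in E\cap J}K_\omega$.
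\end{lemma}

\begin{proof}
Fix $n\ge n_1$ and consider the parameters $\omega\in E\cap J$ for which $\cL_n$ equals a given set $W$. We claim that, for these parameters, $\cL_{2n}$ takes at most $\exp(C\bar L(n)^2)$ values. The lemma follows by applying the claim at the lengths $n_1,2n_1,4n_1,\dots$, since longer words determine shorter ones and each $\cL_n$ has at most $e^{\bar L(n)}$ elements.

Let $N:=bn$, where $b$ is a large fixed integer. Consider the graph whose edges are the $N$-words all of whose $n$-subwords are in $W$, each joining its prefix to its suffix of length $N-1$. It has at most $V:=2(\#W)^b$ vertices. For each edge $e$ choose a point $x_e\in X$ with $e$ in central position, and give $e$ the weight $\Phi_\omega(x_e)$.

The measure $\mu_\omega$ defines a circulation of mean weight at least $-C\theta^{N/2}$, so some simple cycle has at least this mean weight. Take any closed walk of greatest mean weight among those of length at most $V$. If $b$ is large, its periodic measure $\nu$ has deficit at most $C\theta^{N/2}\le e^{-2An}$. By Lemma~\ref{rigid},
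$$\cL_{2n}=\{w:\ |w|=2n,\ \nu[w]>e^{-2n}\}.$$
It thus suffices to split $J$ into $\exp(C\log^2V)$ intervals, on each of which one closed walk is optimal throughout.

Let $s$ be the coordinate on $J$. The difference between the weights, or mean weights, of two walks has the form $c_1+c_2s+c_3\beta(s)$. It is convex or concave, so two cuts split $J$ into intervals on which it has a constant weak sign. Given $Q$ walks, any interval can therefore be split into at most $Q^2$ intervals on which these walks are ranked in a fixed order.

Suppose that on some interval we have a fixed heaviest walk for each pair of endpoints and each length up to $\min\{2^j,V\}$, whenever such walks exist. For $j=0$ this holds on all of $J$. For lengths up to $\min\{2^{j+1},V\}$, a heaviest walk can be obtained by joining two of the chosen walks at its middle vertex. This leaves at most $V^4$ candidates in all, so the passage from $j$ to $j+1$ multiplies the number of intervals by at most $V^8$. After $\lceil\log_2V\rceil$ steps, it remains to compare the mean weights of at most $V^2$ closed walks. The claim follows.
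\end{proof}

\begin{lemma}\label{low}
For almost every $\omega\in\Omega_\infty$ and all large $n$, the subshift $K_\omega$ contains no $k$-rectangle with $k\ge(\log n)^6$ over a word of length $n$, and it has at most $(\log n)^{C_\omega}$ left special words of length $n$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{union} three times, each time to countably many sets $E$ that cover almost all of $\Omega_\infty$.

First, fix $\epsilon>0$ with $(4C_1\epsilon)^{1/20}\le1/6$. Since $K_\omega$ has zero entropy, it is contained in one of the countably many subshifts of finite type $Y$ of entropy less than $\epsilon$. For $E=\{\omega\in\Omega_\infty:K_\omega\subset Y\}$ we may take $H(n)=3\epsilon n$, so that $k(n)\le4C_1\epsilon n$ for large $n$. By induction, Lemma~\ref{union}(iii) gives $L(n)\le C_\omega n^{1/20}$.

Next, we use Lemma~\ref{count} with $\bar L(n)=n^{1/10}$. Then $H(n)=Cn^{1/5}\log n$, and $k(n)\le n^{1/4}$ for large $n$. Now Lemma~\ref{union}(iii) gives $L(n)\le C_\omega\log n$.

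Finally, we use Lemma~\ref{count} with $\bar L(n)=(\log n)^2$. Then $H(n)=C(\log n)^5$, and $k(n)\le(\log n)^6$ for large $n$. Since $p$ grows at most polynomially, parts (i) and (ii) of Lemma~\ref{union} give the result.
\end{proof}

\subsection{Proof of Proposition~\ref{prop}}

Suppose that $\Omega_\infty$ has positive measure, and fix a parameter $\omega\in\Omega_\infty$ that satisfies Lemma~\ref{low}. We derive a contradiction from the cyclic factors $\gamma_N$ of Lemma~\ref{conseq}(i).

For $N\ge n_0(\omega)$, the property $\gamma_N(x)\ne\gamma_N(y)$ of a pair $x,y\in K$ is preserved when both points are shifted. Let $\ell_N$ be the greatest length of an interval on which such a pair agrees. Then
\begin{equation}\label{record}
N-1\le\ell_N<\lambda N .
\end{equation}
The upper bound holds because $\gamma_N$ depends on $\lambda N$ coordinates. For the lower bound, note that $p(N-1)<p(N)\le q_N$. Thus two of the points $x,\sigma x,\dots,\sigma^{q_N-1}x$ agree on $[1,N-1]$, and $\gamma_N$ takes distinct values on them.

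Choose a pair $(x^N,y^N)$ that realizes $\ell_N$ on the interval $[1,\ell_N]$. By maximality, $x^N_0\ne y^N_0$. Let $k$ be a large integer, and consider only the values
$$N=(2\lambda)^ik^2,\qquad1\le i\le k^{1/7}.$$
For these, \eqref{record} gives $k^2\le\ell_N\le\exp(k^{1/6})$. The \emph{type} of $N$ is the pair of words that $x^N$ and $y^N$ display on $[1-2k,k^2]$.

We claim that there are at most $(\log k)^{C_\omega}$ types. Let $S$ be the number of left special words of length $k^2$. The common word $v=x^N_{[1,k^2]}$ is one of them. Consider the tree of left extensions of $v$ by at most $2k$ letters. Each branching node $av$, with $|a|<2k$, begins with a left special word of length $k^2$. Distinct nodes of the same depth have distinct prefixes of length $k^2$. The same is true for nodes of different depths: otherwise the first $k^2-2k$ letters of $v$ would have a period less than $2k$, contrary to Lemma~\ref{conseq}(ii). The tree thus has at most $S$ branching nodes, and at most $1+S\,\#\cA$ leaves. The number of types is at most $S(1+S\,\#\cA)^2$, and the claim follows from Lemma~\ref{low}.

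For large $k$, two of our values $N<N'$ therefore have the same type. Write $(x,y)$ and $(x',y')$ for their pairs, and put $\ell:=\ell_N$. By \eqref{record}, $\ell_{N'}\ge2\lambda N-1>\ell$.

Let $n\le\ell$ be the largest integer such that $x$ and $x'$ agree on $[1,n]$. Then $n\ge k^2$. If we had $n+k\le\ell$, the words displayed by $x,y,x',y'$ on $[1-k,n+k]$ would form a $k$-rectangle over $x_{[1,n]}$. This is excluded by Lemma~\ref{low}, since $k\ge(\log n)^6$. Hence $n>\ell-k$.

It follows that $x$ and $x'$ agree on $[1-2k,n]$, an interval of length greater than $\ell$. So do $y$ and $y'$. Moreover, $x'$ and $y'$ agree on an interval of length $\ell_{N'}>\ell$. By the definition of $\ell$,
$$\gamma_N(x)=\gamma_N(x')=\gamma_N(y')=\gamma_N(y),$$
which contradicts the choice of $(x,y)$.

Thus $\Omega_\infty$ is a null set. For almost every $\omega$, the minimal set $K_\omega$ is finite, that is, a periodic orbit. \qed

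\section*{Appendix: On the stability of closed orbits}

We prove here the two facts used at the beginning of Section~\ref{proof}. For expanding circle maps, the second goes back to \cite{CLT01}.

\begin{lemma}\label{app}
Let $f\in C^1(M)$.
\begin{enumerate}
\item[(i)] Some maximizing measure of $f$ is carried by a minimal set.
\item[(ii)] If $\mu_O$ is maximizing for $f$, and $\psi\ge0$ is a smooth function that vanishes exactly on the closed orbit $O$, then $f-\psi$ is locked.
\end{enumerate}
\end{lemma}

\begin{proof}
By Bowen \cite{Bow73}, the flow on $\Lambda$ is a finite-to-one H\"older factor of the suspension of an irreducible subshift of finite type $\Xi$ under a positive H\"older roof function $\varrho$. Every ergodic measure on $\Lambda$ has an ergodic lift. For $g\in C^1(M)$, let $\hat g(x)$ be the integral of $g$ along the image of the fiber above $x\in\Xi$. Lemma~\ref{mane} gives a function $h_g$ with
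\begin{equation}\label{sub}
\hat g-\beta(g)\varrho\le h_g\circ\sigma-h_g .
\end{equation}
The functions $h_g$ are uniformly bounded and equicontinuous when $g$ ranges over a $C^1$-bounded set. An invariant measure on $\Xi$ corresponds to a maximizing measure of $g$ exactly when \eqref{sub} is an equality on its support.

(i) Take $g=f$. Choose a minimal subset of such a support and an invariant measure on it, and project their suspensions to $\Lambda$.

(ii) The orbit $O$ corresponds to a finite invariant set $\hat O\subset\Xi$, and $\hat\psi>0$ outside $\hat O$. Note that $\beta(f-\psi)=\beta(f)$.

Suppose that $g_i\to f-\psi$ in $C^1$ and that each $g_i$ has an ergodic maximizing measure other than $\mu_O$. An ergodic lift of it has a transitive support $Z_i\subset\Xi$ that is not contained in $\hat O$. Along a subsequence, $h_{g_i}$ converges uniformly to a function $h$, and $Z_i$ converges in the Hausdorff metric to an invariant chain transitive set $Z$. Since $\hat O$ is an isolated invariant set, $Z$ contains a point $x\notin\hat O$.

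On $Z$ we have $\hat f-\hat\psi-\beta(f)\varrho=h\circ\sigma-h$. Comparing with \eqref{sub} for $g=f$, we see that $v:=h-h_f$ satisfies
$$v-v\circ\sigma\ge\hat\psi\qquad\text{on }Z .$$
Choose $c$ with $v(\sigma x)<c<v(x)$ outside the finite set $v(\hat O)$. The shift maps the compact set $Z\cap\{v\le c\}$ into $\{v<c\}$. Hence no sufficiently fine chain in $Z$ leads from $\sigma x$ back to $x$. This contradicts chain transitivity.
\end{proof}

\end{document}
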